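# The sharp weak-type (p,p) constant for the Hilbert and Riesz transforms when p > 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Davis and Janakiraman found the best constant in the weak-type $(p,p)$ inequality for conjugate functions when $1\le p\le2$. We determine it for every $p>2$: it is $4/\pi$ times the logarithmic capacity of an explicit curve. The same constant is sharp for orthogonal differentially subordinate martingales, which solves a problem of Bañuelos, and for each Riesz transform in every dimension.

## 1. Introduction

All inputs and martingales are real valued. Let $R_j$ be the Riesz transform on $\mathbb R^n$ or $\mathbb T^n$, with multiplier $-i\xi_j/|\xi|$. For $n=1$ this is the Hilbert transform $H$. Càdlàg martingales $X,Y$ are *orthogonal* if $[X,Y]$ is constant. We call $Y$ *differentially subordinate* to $X$ if $|Y_0|\le|X_0|$ and $[X]-[Y]$ is nondecreasing. We seek the least $K$ in

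$$\lambda^p\,|\{|R_jf|\ge\lambda\}|\le K\|f\|_p^p\qquad(\lambda>0),\tag{1}$$

and, for orthogonal $X,Y$ with $Y$ differentially subordinate to $X$, in

$$\lambda^p\,\mathbb P\big(\sup_t|Y_t|\ge\lambda\big)\le K\sup_t\mathbb E|X_t|^p\qquad(\lambda>0).\tag{2}$$

### Previous results

For $1\le p\le2$ the best constant is
$$\Big(\frac1\pi\int_{\mathbb R}\Big|\frac2\pi\log|t|\Big|^p\frac{dt}{1+t^2}\Big)^{-1}.$$
For $p=1$ this is due to Davis [5] for $H$, and to Bañuelos and Wang [4] for (2). Janakiraman [7] treated $1\le p\le2$. In November 2026, Bañuelos, Hormozi and Volberg [2,3] extended this range to Riesz transforms.

Finding the constant for $p>2$ is Problem 1 in Bañuelos's survey [1]. Without orthogonality, the martingale constant is $p^{p-1}/2$ (Suh [11]). The best upper bound for (1) that I know of comes from Osękowski's sharp inequality [8] for a different norm on $L^{p,\infty}$. For $p\ge2$ and $q=p/(p-1)$, it reads
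$$\int_E|R_jf|\le C_p\|f\|_p|E|^{1/q},\qquad C_p^q=\frac{4\Gamma(q+1)}{\pi^q}\sum_{k\ge0}\frac1{(2k+1)^q}.$$
It gives $K\le C_p^p$.

### New results

From now on $p>2$, $\alpha=p-1$ and $\theta=\pi/(2\alpha)$. Consider the arc
$$\gamma(\phi)=\Big(\csc\theta+i\,e^{i\phi/\alpha}(\sin\phi)^{1/\alpha}\Big)^{\alpha},\qquad0\le\phi\le\frac\pi2 .$$
Together with its reflections in the coordinate axes, it forms a Jordan curve $\Gamma_p$. With cap denoting logarithmic capacity, put
$$\boxed{K_p=\frac4\pi\operatorname{cap}\Gamma_p .}$$

**Theorem 1.** *For $p>2$, the best constant in (2) is $K_p$. It is also the best constant in (1), on $\mathbb R^n$ and on $\mathbb T^n$, for all $n$ and $j$. Moreover,*
$$\max\Big\{\csc^\alpha\theta,\ \frac4\pi\cot^\alpha\theta\Big\}\le K_p\le\frac4\pi(1+\csc^2\theta)^{\alpha/2},\tag{3}$$
*so that*
$$K_p=\frac4\pi\Big(\frac{2(p-1)}\pi\Big)^{p-1}\big(1+O(1/p)\big)\qquad(p\to\infty).$$

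**Theorem 2.** *For every measurable $E\subset\mathbb R$ with $0<|E|<\infty$,*
$$\min\{\|f\|_p^p:\ Hf\ge1\text{ a.e. on }E\}=|E|/K_p .$$
*The minimizer is unique, and it is a universal function of $\chi_E+iH\chi_E$.*

At $p=2$ the curve degenerates to two tangent circles of capacity $\pi/4$, which recovers the constant $1$. For $p>2$ I do not know an elementary expression for the capacity. We show in Section 4 that $K_p<C_p^p$ for every $p>2$, and that $C_p^p/K_p\to e/2$.

### Method and credit

Section 4 shares two ingredients with the work of Curbera, Okada and Ricker [6]. They combine Parseval's formula with an estimate for the finite Hilbert transform of $\chi_E$ that does not depend on the shape of $E$. This reflects the Stein–Weiss identity [10]
$$|\{|H\chi_E|>\lambda\}|=\frac{2|E|}{\sinh\pi\lambda}.\tag{4}$$
Pairing $Hf$ with $\chi_E$ gives exactly $C_p$. We pair it instead with $\operatorname{Re}W(\chi_E+iH\chi_E)$ for a suitable analytic function $W$. This test function is still insensitive to the shape of $E$. The optimal $W$ solves a free boundary problem, which a conservation law reduces to the exterior conformal map of $\Gamma_p$.

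We then use a Poisson integral to split $W$ into elementary pieces, which are related to the inversion of the airfoil equation, the other theme of [6]. For Riesz transforms we apply to each piece a concavity estimate (Lemma 7) and the variational confinement argument of [2,3], which we reprove in the form needed (Lemma 8).

## 2. The curve

Write $K=K_p$ and $\gamma=c^\alpha$, where $c(\phi)=\csc\theta+ire^{i\phi/\alpha}$ and $r=(\sin\phi)^{1/\alpha}$. The arc $c$ is simple because $r$ increases. Its endpoints are $\csc\theta$ and $e^{i\theta}\cot\theta$. For $0<\phi<\pi/2$,
$$\operatorname{Im}(e^{-i\theta}c)=r\cos(\theta-\phi/\alpha)-1<0,\qquad
\operatorname{Im}(e^{-i\phi/\alpha}c)=r-\frac{\sin(\phi/\alpha)}{\sin\theta}>0 .$$
The second inequality holds because $r>\sin\phi$ and $\sin(\phi/\alpha)/\sin\phi$ increases to $\sin\theta$. These inequalities and a differentiation give
$$\frac\phi\alpha<\arg c<\theta,\qquad c'(\phi)=\frac{ir}{\alpha\sin\phi}\,e^{ip\phi/\alpha}.\tag{5}$$
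Thus $\gamma$ joins $\csc^\alpha\theta$ to $i\cot^\alpha\theta$ inside the first quadrant, and $\Gamma_p$ is a Jordan curve.

Let $\Psi(\zeta)=(\operatorname{cap}\Gamma_p)\zeta+O(1/\zeta)$ map $\{|\zeta|>1\}$ conformally onto the exterior of $\Gamma_p$. It commutes with reflection in both axes. Put
$$S=\{\tau=\sigma+it:0<\sigma<1\},\qquad S_+=S\cap\{t>0\},\qquad v(\tau)=\Psi\Big(\cot\frac{\pi\tau}4\Big).$$
Then $v$ maps $S$ onto the part of the right half-plane outside $\Gamma_p$, and it maps $S_+$ onto the lower half of that region. The left line $\sigma=0$ goes into the imaginary axis, and the right line $\sigma=1$ goes into $\Gamma_p$. Near $0$,
$$v(\tau)=\frac K\tau\big(1+O(\tau^2)\big),\tag{6}$$
with an analytic error term.

*Proof of (3).* The quantity $|c|^2=\csc^2\theta-2r\sin(\phi/\alpha)/\sin\theta+r^2$ lies between $\cot^2\theta$ and $1+\csc^2\theta$. Comparison with discs gives the two bounds containing $4/\pi$.

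By (5), the derivative $(1/\gamma)'=-\alpha c^{-p}c'$ has argument $-\pi/2-s$, where $0<s=p(\arg c-\phi/\alpha)<p\theta<\pi$. So $\operatorname{Re}(1/\gamma)$ decreases from $\sin^\alpha\theta$. The maximum principle gives $\operatorname{Re}(1/v)\le\sigma\sin^\alpha\theta$ in $S$. By (6), $K\ge\csc^\alpha\theta$. In particular $K>1$. ∎

## 3. Two conformal maps

We use the Phragmén–Lindelöf principle for functions of size $O(e^{|t|})$ in vertical strips and half-strips of width at most $2$. We also use the following variant.

**(P)** *Let $h$ be harmonic in $S$, bounded on bounded sets, and continuous up to $\partial S$ off a finite set. Suppose its boundary values and $\int_0^1|h(\sigma+it)|\,d\sigma$ are $O(e^{|t|})$. Then $h$ is the Poisson integral of its boundary values.*

Indeed, after subtracting the Poisson integral, the Fourier sine coefficients in $\sigma$ are combinations of $e^{\pm k\pi t}$, so they vanish. The Poisson integral is a positive convolution in $t$. Hence $h$ increases in $t$ if both of its boundary functions do.

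**Proposition 3.** *There are functions $z=y+ix$ and $W$, analytic in $S$, continuous on $\overline S$ and real on $[0,1]$, with the following properties.*

**(a)** $\alpha Wz'+(1-z)W'=1/K$.

**(b)** *$\operatorname{Im}W=x|x|^{\alpha-1}$ on $\partial S$. Also $\operatorname{Re}W=0$ on the left line and $y=1$ on the right line.*

**(c)** *As $\tau\to0$, we have $W\sim\tau/K$, $z\sim(\tau/K)^{1/\alpha}\csc\theta$ and $z'=O(|\tau|^{1/\alpha-1})$. As $|t|\to\infty$, we have $|z|+|W|\le e^{o(|t|)}$ uniformly.*

**(d)** *$\operatorname{Re}W$, $\operatorname{Re}z'$ and $\operatorname{Re}W'$ are positive in $S$. In $S_+$,*
$$x>0,\qquad\operatorname{Im}W\ge x^\alpha,\qquad\operatorname{Im}z'\le0,\qquad\operatorname{Im}W'\le0 .$$

**(e)** *$z$ is a homeomorphism of $\overline S$ onto $\{y+ix:b(x)\le y\le1\}$. Here $b$ is even, continuous, smooth off $0$ and nondecreasing in $|x|$, and $b(0)=0<b(x)<1$ for $x\ne0$.*

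Note that $y$ denotes the *real* part of $z$. The construction rests on the observation that (b) forces the boundary values of $(1-z)/W^{1/\alpha}$ to lie on explicit curves.

*Proof.* **Step 1: definition.** Let $u=v^{1/\alpha}-\csc\theta$. It is univalent in $S$, and it is positive and decreasing on $(0,1)$. For $t>0$,
$$u(it)=e^{-i\theta}(\rho(t)-i),\qquad u(1+it)=-ie^{-i\phi(t)/\alpha}(\sin\phi(t))^{1/\alpha}.\tag{7}$$
Here $\rho$ decreases from $\infty$ to $0$, and $\phi$ increases from $0$ to $\pi/2$. Also $|u|\to1$ uniformly as $|t|\to\infty$.

These boundary arcs are analytic, so $u$ continues across $\partial S\setminus\{0,1\}$ with $u'\neq0$. Near $u(1)=0$ the boundary is the regular $C^2$ curve
$$r\mapsto-ir\exp\big(-\tfrac i\alpha\arcsin(r|r|^{\alpha-1})\big).$$
By Kellogg's theorem [9, Ch. 3], $u'$ is continuous and nonzero at $1$. Using the branches that are positive on $(0,1)$, define
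$$w=(-\alpha Ku')^{-1/p},\qquad W=w^\alpha,\qquad z=1-uw .$$
Substituting $u=(1-z)/w$ in $-\alpha Kw^pu'=1$ gives (a). By (6),
$$w=(\tau/K)^{1/\alpha}(1+O(\tau^2)),\qquad z=w\csc\theta+O(\tau^2),$$
with analytic error terms. This is the first half of (c).

**Step 2: boundary values.** Differentiate (7), using (5) and $p\theta=\pi/2+\theta$. For $t>0$ we find
$$\arg w(it)=\theta,\qquad\arg w(1+it)=\phi(t)/\alpha .\tag{8}$$
The branches are fixed by the expansion at $0$ and by continuity at $1$. On the left half-line this gives $1-z=|w|(\rho-i)$ and $W=i|w|^\alpha$. On the right half-line it gives $1-z=-i|w|(\sin\phi)^{1/\alpha}$ and $W=|w|^\alpha e^{i\phi}$. By symmetry in the real axis, (b) follows. We also see that $y<1$ on the left line.

**Step 3: monotonicity and growth.** Koebe's estimate $|u''/u'|\le4/\operatorname{dist}(\tau,\partial S)$ gives
$$|\arg w|\le C\Big(1+|t|+\log\frac1{\sigma(1-\sigma)}\Big).$$
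By (P), $\arg w$ is the Poisson integral of the odd, nondecreasing data (8). Thus $|\arg w|<\theta$, so $\operatorname{Re}W>0$, and $\partial_t\arg w\ge0$.

The function $u$ omits $(-\infty,0]$. So $\arg(uw)$ is also a bounded harmonic function. Its boundary values for $t>0$ are $-\operatorname{arccot}\rho(t)$ on the left and $-\pi/2$ on the right. Thus $|\arg(uw)|<\pi/2$ and $\partial_t\arg(uw)\le0$.

Apply Hopf's lemma to $\arg w$ on the upper left half-line, and to $\arg(uw)$ on the upper right half-line. On these half-lines $x$ equals $|w|$ and $|uw|$ respectively. The Cauchy–Riemann equations therefore give
$$\partial_tx>0\quad\text{on }\partial S\setminus\{0,1\}.\tag{9}$$

The same equations show that $|w|$ is nondecreasing and $|uw|$ is nonincreasing in $\sigma$. Since $|u|\to1$, the ratio $|w(\sigma+it)|/|w(it)|$ tends to $1$ uniformly as $t\to\infty$. Also $\arg w\to\theta$ uniformly, so $w'/w\to0$ on the line $\sigma=1/2$. Hence $\log|w|=o(t)$, which completes (c).

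Finally, $|w(it)|$ increases, and
$$\int_1^\infty|w(it)|^{-p}\,dt=\alpha K\int_1^\infty|\rho'|\,dt<\infty .$$
Hence $|z|\to\infty$ uniformly as $t\to\infty$, and $x\to\infty$ on both boundary lines.

**Step 4: univalence and signs.** By (P), (9) and (b), both $\operatorname{Re}z'=\partial_tx$ and $\operatorname{Re}W'=\partial_t\operatorname{Im}W$ are positive. In particular $x>0$ in $S_+$. Since $S$ is convex, $z$ is univalent. It is proper on $\overline S$, and it maps the two boundary lines bijectively onto a graph $y=b(x)<1$ and the line $y=1$. So it is a homeomorphism onto the closed region between them.

The function $h=\operatorname{Im}W-x^\alpha$ is superharmonic in $S_+$, because $\alpha>1$. It vanishes on $\partial S_+$, so $h\ge0$. Consequently
$$\partial_\sigma h=\operatorname{Im}W'-\alpha x^{\alpha-1}\operatorname{Im}z'$$
is $\ge0$ on the left half-line and $\le0$ on the right half-line. By (b), $W'$ is real on the left and $z'$ is real on the right. Thus the bounded harmonic functions $\arg z'$ and $\arg W'$ are $\le0$ on $\partial S_+\setminus\{0,1\}$, and hence in $S_+$. This proves (d).

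Since $\partial_ty=-\operatorname{Im}z'\ge0$ for $t>0$, the function $b$ is nondecreasing in $|x|$. By (c), $b(x)\sim|x|\cot\theta$ near $0$. This proves (e). ∎

## 4. Proof of Theorem 2

The function
$$\tau_E(\zeta)=\frac i\pi\int_E\frac{ds}{\zeta-s}$$
maps the upper half-plane into $S$. It is the Poisson integral of $\chi_E+iH\chi_E$. By Proposition 3(c),
$$|z(\tau)|^p+|W(\tau)|^q\le C|\tau|^qe^{|\tau|}.$$
The right side is a convex function of $\tau$. So (4) and Jensen's inequality show that $z\circ\tau_E$ and $W\circ\tau_E$ belong to the Hardy spaces $H^p$ and $H^q$, respectively. On $\mathbb R$ put
$$f=-\operatorname{Im}z(\tau_E),\qquad g=\operatorname{Re}W(\tau_E)\ge0 .$$
Then $Hf=\operatorname{Re}z(\tau_E)$ and $Hg=\operatorname{Im}W(\tau_E)$. By Proposition 3(b),
$$Hf=1\text{ on }E,\qquad g=0\text{ off }E,\qquad Hg=-f|f|^{p-2}.$$
Parseval's formula gives
$$\int g=\int g\,Hf=-\int f\,Hg=\|f\|_p^p .$$
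As $h\to\infty$, we have $\pi h\,\tau_E(ih)\to|E|$ and $\pi h\,W(\tau_E(ih))\to\int g$. Since $W\sim\tau/K$ at $0$, we get $\|f\|_p^p=\int g=|E|/K$.

If $f_1\in L^p$ and $Hf_1\ge1$ on $E$, then
$$\|f\|_p^p=\int g\le\int g\,Hf_1=-\int f_1\,Hg\le\|f_1\|_p\|f\|_p^{p-1}.$$
So $f$ is a minimizer. It is unique by strict convexity of $L^p$. ∎

*Comparison with $C_p$.* By (4), $\|H\chi_E\|_q=C_p|E|^{1/q}$. Hölder's inequality applied to $|E|=-\int fH\chi_E$ gives $K\le C_p^p$. Equality would force $x(1+it)$ to be a multiple of $t^{1/\alpha}$ for $t>0$. That is impossible, because $z$ reflects analytically across the whole right line. Expanding $C_p^q=4\Gamma(q+1)\pi^{-q}(1-2^{-q})\zeta(q)$ at $q=1$ gives $C_p^p\sim(2e/\pi)(2\alpha/\pi)^\alpha$. By (3), $C_p^p/K\to e/2$.

## 5. The Bellman function

For $a\in\mathbb R$ and $|\sigma|<1$ put
$$W_a(\tau)=\frac2\pi\log\tan\frac{\pi(1+\tau-ia)}4,\qquad W_a'(\tau)=\sec\frac{\pi(\tau-ia)}2 .$$
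Then $|\operatorname{Im}W_a|<1$, with boundary values $\operatorname{sgn}(t-a)$ on $\sigma=\pm1$. The real part of $W_a$ vanishes on $\sigma=0$ and is positive in $S$. Also $\operatorname{Re}W_a'>0$. On $\overline S$, the function $W_a$ is bounded away from a logarithmic singularity at $1+ia$. For $E=(-1,1)$, the function $-\frac12\operatorname{Re}W_0(\tau_E)$ is the airfoil inverse of $\chi_{[0,1)}$ computed in [6, §5].

Given $(x,y)\in\mathbb R^2$, define $\tau(x,y)\in\overline S$ by
$$z(\tau(x,y))=\min\{1,\max\{|y|,b(x)\}\}+ix .$$
For $F=W$ or $F=W_a$ let
$$U_F(x,y)=\operatorname{Re}\int_0^{\tau(x,y)}F\,z'\,d\tau .$$
The singularities of $Fz'$ are integrable, so $U_F$ is continuous. Write $U_a=U_{W_a}$ and $B=pK\,U_W$.

**Lemma 4.** *Each $U_F$ is superharmonic on $\mathbb R^2$, concave in $x$, nondecreasing in $|y|$, and convex in $y$ on $[-1,1]$. In addition:*

**(i)** *$B(x,y)\ge\chi_{\{|y|\ge1\}}-K|x|^p$, with equality if $|y|\le b(x)$ or $|y|\ge1$.*

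**(ii)** *$U_a$ is uniformly continuous and $1$-Lipschitz in $x$. There are constants $c_a,r_a$ such that $U_a=c_a-|x-r_a|$ for $|y|\ge1$, and $U_a+|x-r_a|$ is bounded.*

*Proof.* The function $\arg F'-\arg z'$ is bounded and harmonic in $S$. On each boundary line one of its two terms vanishes, and the other lies in $[-\pi/2,\pi/2]$. Hence $\operatorname{Re}(F'/z')\ge0$.

Since $\operatorname{Re}F=0$ on the left line, $U=U_F$ is $C^1$ in $\{|y|<1\}$, with
$$U_x=-\operatorname{Im}F(\tau(x,y)),\qquad U_y=\operatorname{sgn}(y)\operatorname{Re}F(\tau(x,y)).$$
The formula for $U_x$ also holds for $|y|\ge1$, away from the singularity of $W_a$. Where $b(x)<|y|<1$, we have $U_{yy}=-U_{xx}=\operatorname{Re}(F'/z')\ge0$. In the other regions $U$ is a function of $x$ alone. It is concave there, because $\operatorname{Im}F$ is nondecreasing along each boundary line. This proves the concavity, monotonicity and convexity statements.

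In $\{|y|<1\}$, the function $U$ is $C^1$ and has $\Delta U\le0$ off the curves $|y|=b(x)$. It is therefore superharmonic there, the origin being removable. Everywhere we have $U(x,y)\le U(x,1)$, with equality for $|y|\ge1$. Since $U(\cdot,1)$ is concave, the mean value inequality also holds at points with $|y|\ge1$.

Integrating Proposition 3(a) gives
$$pK\int_0^\tau Wz'\,d\tau=\tau-K(1-z)W .$$
By Proposition 3(b), the real part is $-K|x|^p$ on the left line and $1-K|x|^p$ on the right line. With monotonicity in $|y|$, this proves (i).

For (ii), take $r_a=x(1+ia)$. The gradient formulas give $|\partial_xU_a|\le1$, and $\partial_xU_a=-\operatorname{sgn}(x-r_a)$ for $|y|\ge1$. They also show that $\partial_yU_a$ is bounded where $|x-r_a|\ge1$. Together with continuity, these facts give (ii). ∎

**Lemma 5.** *Let $\beta(t)=\operatorname{Im}W(1+it)$, an odd increasing function. Then, locally uniformly on $\mathbb R^2$,*
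$$B=\lim_{M\to\infty}\frac{pK}2\int_{-M}^MU_a\,d\beta(a).$$

*Proof.* Reflect $W$ across $\sigma=0$. In the strip $|\sigma|<1$, the function $\operatorname{Im}W$ is then the Poisson integral of $\beta$, placed on both sides. Put $W^M=\frac12\int_{-M}^MW_a\,d\beta(a)$. Its imaginary part is the Poisson integral of $\beta$ truncated at $\pm\beta(M)$.

So $\operatorname{Im}(W-W^M)$ vanishes on the boundary for $|t|<M$. By Proposition 3(c), it tends to $0$ uniformly on bounded sets. Also $\operatorname{Re}(W-W^M)(0)=0$. By reflection across $\sigma=\pm1$, it follows that $W-W^M\to0$ uniformly on bounded subsets of $S$. Now integrate against $z'\,d\tau$. ∎

**Lemma 6.** *If $|y|^p\le K|x|^p$, then $B(x,y)\le0$. In particular this holds when $|y|\le|x|$.*

*Proof.* For $y=0$ or $|y|\ge1$, use Lemma 4(i). The function $B$ is even in each variable and concave in $x$. It therefore suffices to fix $0<\ell<1$ and show that $\eta:=B(\ell K^{-1/p},\ell)\le0$.

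Put $\omega=W'/z'$. We first claim that
$$x\operatorname{Re}\omega\le\alpha\operatorname{Im}W\quad\text{in }S_+.\tag{10}$$
Divide Proposition 3(a) first by $z'$ and then by $W'$, and take imaginary parts. By Proposition 3(d),
$$\alpha\operatorname{Im}W+(1-y)\operatorname{Im}\omega-x\operatorname{Re}\omega\ge0,\qquad
\alpha\operatorname{Im}(W\bar\omega)\ge x|\omega|^2 .$$
If $\operatorname{Im}\omega\le0$, the first inequality gives (10). If $\operatorname{Im}\omega>0$, then $\operatorname{Im}(W\bar\omega)\le|\omega|\operatorname{Im}W$ because $\operatorname{Re}W>0$, and the second inequality gives (10).

By (10), the function $\mu(x)=\operatorname{Im}W(\tau(x,\ell))/x^\alpha$ is nonincreasing for $x>0$. By Proposition 3(d), $\mu\ge1$. As a function of $K|x|^p$, the function $B(x,\ell)$ has derivative $-\mu$, so it is convex. Its tangent line at $\ell^p$ gives, with some $\mu_0\ge1$,
$$B(x,\ell)\ge\eta+\mu_0(\ell^p-K|x|^p)\qquad(x\in\mathbb R).\tag{11}$$

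With $y+ix=z(\tau)$, consider
$$h(\tau)=B(\ell x,\ell y)-\mu_0\ell^pB(x,y)-\eta\sigma .$$
It is superharmonic in $S$ and of size $e^{o(|t|)}$. It is nonnegative on the right line by (11), and on the left line by Lemma 4(i). Hence $h\ge0$.

For real $\tau=\sigma\downarrow0$ we have $x=0$ and
$$0\le B(0,\ell y)\le B(0,y)=pK\int_0^\sigma Wz'\,d\tau=o(\sigma).$$
Therefore $\eta\le0$. ∎

## 6. The martingale inequality

Assume $\|X\|_p:=\sup_t\|X_t\|_p<\infty$. The jumps satisfy $\Delta X\,\Delta Y=0$ and $|\Delta Y|\le|\Delta X|$. So $Y$ is continuous, $d[X^c,Y]=0$ and $d[Y]\le d[X^c]$.

Let $B^\delta$ be the convolution of $B$ with a radial mollifier supported in a disc of radius $\delta$. It is smooth, superharmonic and concave in $x$, and
$$\chi_{\{|y|\ge1+\delta\}}-K(|x|+\delta)^p\le B^\delta\le B .$$
In Itô's formula for $B^\delta(X,Y)$, the jump terms are nonpositive by concavity. The second-order term is half of
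$$B^\delta_{xx}\,\big(d[X^c]-d[Y]\big)+\big(B^\delta_{xx}+B^\delta_{yy}\big)\,d[Y]\le0 .$$
Thus $B^\delta(X,Y)$ is a local supermartingale. By Doob's inequality it is dominated by an integrable variable, so it is a supermartingale. By Lemma 6 its initial value is nonpositive. Stopping at $T=\inf\{t:|Y_t|\ge1+\delta\}$ gives
$$\mathbb P(T<\infty)\le K(\|X\|_p+\delta)^p .$$
Letting $\delta\downarrow0$ and using homogeneity proves (2) with $K=K_p$.

## 7. Riesz transforms

We may take $j=1$. Following [2,3], we discretize the other variables. Let $G\subset\mathbb T^{n-1}$ be the grid of mesh $2\pi/N$, and let $L\ge0$ be the nearest-neighbour difference approximation to $-\Delta$ on $G$. On $\mathbb X=\mathbb T\times G$, with normalized measure, let $\partial$ be the derivative along $\mathbb T$. Set
$$D=|\partial|,\qquad A=(D^2+L)^{1/2},\qquad R=-\partial A^{-1},\qquad H=-\partial D^{-1},$$
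where $R$ and $H$ vanish at horizontal frequency $0$.

Then $AR=-\partial$ and $R^*=-R$. By subordination, $e^{-sA}$ is a symmetric Markov semigroup. The kernel of $A$ consists of the constants. The multipliers show that
$$\|D(R-H)f\|_2\le C_N\|f\|_2,\qquad
\|\hat f(k)\|_{L^2(G)}\le C_N\|\widehat{Rf}(k)\|_{L^2(G)}\quad(k\ne0).\tag{12}$$
Fix $a\in\mathbb R$, and write $U=U_a$, $c=c_a$, $r=r_a$.

**Lemma 7.** *If $f\in L^2(\mathbb X)$ has mean $m$ and $|Rf|\le1$, then $\int U(f,Rf)\le U(m,0)$.*

*Proof.* By continuity we may assume $|Rf|\le\kappa<1$, and we may replace $U$ by a mollification. Then $U$ is smooth and Lipschitz. On $\{|y|\le\kappa\}$ it satisfies $U_{xx}\le0\le U_{yy}$ and $\Delta U\le0$.

Put $P=e^{-sA}f$, $Q=e^{-sA}Rf$ and $I(s)=\int U(P,Q)$. Dots denote $\partial_s$ and primes denote $\partial$. We have
$$|Q|\le\kappa,\qquad\dot Q=P',\qquad\ddot P=-P''+LP,\qquad\ddot Q=-Q''+LQ .$$
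Use $\dot Q=P'$ to write
$$\dot I=\int\big(U_x\dot P-U_y\dot Q+2U_yP'\big).$$
Differentiate again and integrate by parts on $\mathbb T$. All terms containing $U_{xy}$ cancel, and
$$\ddot I=\int\Big[\Delta U\,(\dot P^2+P'^2)-U_{yy}\,(\dot P+Q')^2\Big]+\int\big(U_x\,LP-U_y\,LQ\big).$$
The first integral is nonpositive. The second is a positive combination, over the edges of $G$, of integrals of
$$(\mathrm dU_x)(\mathrm dP)-(\mathrm dU_y)(\mathrm dQ),$$
where $\mathrm d$ is the increment along the edge. This expression is the average of $U_{xx}(\mathrm dP)^2-U_{yy}(\mathrm dQ)^2\le0$ over the segment joining the two values of $(P,Q)$.

So $I$ is concave. It tends to $U(m,0)$ as $s\to\infty$, and is therefore nondecreasing. ∎

**Lemma 8.** *Lemma 7 holds without the assumption $|Rf|\le1$.*

*Proof.* Fix $0<\delta<1$. Let $V$ be the mollification of $U$ in the variable $y$ only, with a kernel supported in $[-\delta,\delta]$. By Lemma 4:

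- $V$ is superharmonic, and it is concave and $1$-Lipschitz in $x$;
- $V\le c-|x-r|$, with equality for $|y|\ge1+\delta$;
- $V_y$ is bounded and Lipschitz.

On the $L^2$ functions of mean $m$, consider the continuous functional
$$J(f)=\int V(f,Rf)-\frac\delta2\|Rf\|_2^2 .$$

**Step 1: a regular maximizer.** Let $\Pi_t=e^{-tD}$, with Poisson kernel $\pi_t$. Put $g=Rf$, $d=g-Hf$ and $\eta=V_y(f,g)$. On each circle, $f+iHf$ is the boundary function of an analytic function. Vertical translates of $V$ are superharmonic, so
$$V(\Pi_tf,\Pi_tg)(s)\ge\int_{\mathbb T}\pi_t(s-s')\,V\big(f(s'),\,g(s')+\Pi_td(s)-d(s')\big)\,ds' .$$
Apply Taylor's formula in $y$ and integrate:
$$\int V(\Pi_tf,\Pi_tg)\ge\int V(f,g)+\langle\eta,\Pi_{2t}d-d\rangle-C\big(\|d\|_2^2-\|\Pi_td\|_2^2\big).$$
By (12), with $C$ independent of $t$ and $f$,
$$J(\Pi_tf)\ge J(f)+\frac\delta2\big(\|g\|_2^2-\|\Pi_tg\|_2^2\big)-Ct\,(1+\|f\|_2^2).\tag{13}$$

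Along a maximizing sequence, $\|f\|_1$ and $\|Rf\|_2$ are bounded. By (12) and the finiteness of $G$, so is $\|f\|_2$. From now on let $f$ be a weak limit point of such a sequence. Since $\Pi_t$ is compact, (13) gives $\sup J\le J(\Pi_tf)+C't$. Letting $t\downarrow0$ shows that $f$ is a maximizer.

For this $f$, (13) gives $\|g\|_2^2-\|\Pi_tg\|_2^2=O(t)$. So $g$ lies in the Sobolev space $\mathcal H=\operatorname{Dom}D^{1/2}=\operatorname{Dom}A^{1/2}$. By (12), so does $f$. Hence every Lipschitz function of $(f,g)$ lies in $\mathcal H$.

**Step 2: the Euler equation.** Since $V_y$ is Lipschitz, the concave functional
$$f_1\mapsto\int V(f_1,g)+\langle\eta-\delta g,Rf_1\rangle$$
has the same one-sided directional derivatives at $f$ as $J$. So $f$ maximizes it among functions of mean $m$. By the Lagrange multiplier rule, for some constant $\kappa$, the function $f$ maximizes $\int(V(f_1,g)+\rho f_1)$ over all $f_1\in L^2$, where
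$$\rho=\kappa-R(\eta-\delta g)\in\mathcal H .$$
This maximization is pointwise almost everywhere. Hence
$$|\rho|\le1,\qquad\rho\cdot(f-r)=|f-r|\ \text{ on }\{|g|\ge1+\delta\},\qquad A\rho=\partial\eta-\delta\,\partial g .\tag{14}$$

**Step 3: confinement.** Let
$$\nu(y)=\min\{1,(|y|-1-\delta)_+\},\qquad\Xi(y)=\int_0^y\nu .$$
Let $f_M$ be $f-r$ truncated at $\pm M$. We test the last identity in (14) against $\psi=\nu(g)f_M\in\mathcal H$. Since $\rho\psi=|\psi|$ and $|e^{-sA}\rho|\le1$,
$$\langle A\rho,\psi\rangle=\lim_{s\downarrow0}s^{-1}\langle\rho-e^{-sA}\rho,\psi\rangle\ge0 .$$

Let $\Delta_h$ be the difference operator of step $h$ on $\mathbb T$. For $\varphi,\varphi_1\in\mathcal H$, Fourier series give
$$\langle\partial\varphi,\varphi_1\rangle=\lim_{h\downarrow0}h^{-1}\langle\Delta_h\varphi,\varphi_1\rangle,\qquad\|\Delta_h\varphi\|_2^2=o(h).$$
Since $\eta\psi=0$, we have $|\psi\,\Delta_h\eta|\le|\Delta_h\psi|\,|\Delta_h\eta|$. Therefore $\langle\partial\eta,\psi\rangle=0$. Similarly, the bound $|\Delta_h\Xi(g)-\nu(g)\Delta_hg|\le|\Delta_hg|^2$ gives $\langle\partial g,\psi\rangle=\langle\partial\Xi(g),f_M\rangle$.

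So (14) yields $\langle\partial\Xi(g),f_M\rangle\le0$. As $M\to\infty$, $f_M\to f-r$ weakly in $\mathcal H$. Since $Ag=-\partial f$, we obtain
$$0\ge\langle\Xi(g),Ag\rangle\ge\langle\Xi(g),A\,\Xi(g)\rangle .$$
The second inequality holds because $e^{-sA}$ is symmetric Markov and $0\le\Xi'\le1$. Thus $\Xi(g)$ is constant. Since $g$ has mean zero, this constant is $0$. Hence $|g|\le1+\delta$.

**Step 4: conclusion.** The inequality $J(f)\ge J(m)$ bounds $\|f\|_1$ independently of $\delta$. Let $f_0\in L^2$ be any function of mean $m$. As $\delta\downarrow0$, Lemmas 4(ii) and 7 give
$$\int U(f_0,Rf_0)\le J(f)+o(1)\le\int U\Big(\frac f{1+\delta},\frac g{1+\delta}\Big)+o(1)\le U(m,0)+o(1).\qquad∎$$

## 8. Proof of Theorem 1

The bounds (3) were proved in Section 2, and inequality (2) in Section 6.

**The torus.** Let $f$ be a trigonometric polynomial on $\mathbb T^n$ with mean $m$. Apply Lemma 8 to its restriction to $\mathbb X$, and let $N\to\infty$. The finitely many relevant multipliers of $R$ converge to those of $R_1$, and the Riemann sums converge. Thus
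$$\int_{\mathbb T^n}U_a(f,R_1f)\le U_a(m,0)\qquad(a\in\mathbb R).$$
By Lemma 5,
$$\int_{\mathbb T^n}B(f,R_1f)\le B(m,0)\le0 .$$
Lemma 4(i), density and homogeneity give (1) on $\mathbb T^n$ with $K=K_p$.

**From $\mathbb T^n$ to $\mathbb R^n$.** Any constant valid on $\mathbb T^n$ is valid on $\mathbb R^n$. To see this, periodize $f\in C_c^\infty(\mathbb R^n)$ with periods tending to infinity. The Riesz transforms of the periodizations are Riemann sums for the Fourier integral of $R_1f$, and they converge to it pointwise. Fatou's lemma and density give the claim.

**From $\mathbb R^n$ to $\mathbb R$.** Any constant valid on $\mathbb R^n$ is valid on $\mathbb R$. To see this, apply (1) to $f(s_1)\chi_{[0,1]^{n-1}}(\delta s')$ with $f\in L^2\cap L^p$, and rescale $s'$. The multiplier becomes $-i\xi_1(\xi_1^2+\delta^2|\xi'|^2)^{-1/2}$. As $\delta\downarrow0$, the transforms converge in $L^2$ to $Hf\otimes\chi_{[0,1]^{n-1}}$. Fatou's lemma and density again give the claim.

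**Sharpness.** By Theorem 2, no constant smaller than $K_p$ is valid on $\mathbb R$. By the two preceding paragraphs, none is valid on $\mathbb R^n$ or on $\mathbb T^n$.

Finally, any constant valid in (2) is valid in (1) on $\mathbb T$. Take $X$ and $Y$ to be the harmonic extensions of $f$ and its conjugate, evaluated along Brownian motion started at the centre of the disc and stopped on the circle. Hence $K_p$ is sharp in (2), even if $\sup_t|Y_t|$ is replaced by $|Y_\infty|$. ∎
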